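\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\usepackage{fullpage}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cpt}{\mathbb K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Oinf}{\mathcal O_\infty}
\newcommand{\h}{\mathtt h}
\newcommand{\pNSp}{\mathtt{NSp'}}
\newcommand{\KKcat}{\mathtt{KK}}
\newcommand{\ikk}{\mathtt{KK}_\infty}
\newcommand{\uct}{\mathtt{KK}^{\mathtt{bt}}_\infty}
\newcommand{\Mod}{\mathtt{Mod}}
\newcommand{\Mat}{\mathtt{Mat}}
\newcommand{\K}{\mathrm K}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\ku}{\mathrm{ku}}
\newcommand{\HH}{\mathrm{HH}}
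\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\st}{\mathrm{s}}
\newcommand{\prot}{\hat{\otimes}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Algebraicity of bootstrap categories and non-algebraicity of the Kasparov category}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{19K35, 18G80, 46L85, 55P43, 46L10}
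\keywords{noncommutative spectra, algebraic triangulated categories, bootstrap categories, bivariant $\K$-theory, property (T), Jiang--Su algebra}

\begin{abstract}
Mahanta proved that the Kasparov category $\KKcat$ of separable $C^*$-algebras is topological and that the bootstrap category in his colocalization $\h\pNSp[\cpt^{-1}]$ of noncommutative spectra is additively equivalent to $D(\ZZ[u,u^{-1}])$. We show that the equivalence can be chosen to be exact, without inverting any prime. Hence the derived category of $\KU$ and the UCT class of Rosenberg--Schochet are algebraic, which answers a question of Bentmann, Mahanta, and Patchkoria. Then we prove that $\KKcat$ itself is not algebraic, i.e., it admits no differential graded enhancement. The proof combines a new obstruction to algebraicity with a homology theory built from Kazhdan projections. Finally we show that the colocalizations $\pNSp[\cZ^{-1}]$ and $\pNSp[\cpt^{-1}]$ coincide, so that both results also hold for the Jiang--Su algebra $\cZ$.
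\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\begin{center}
{\bf Introduction}
\end{center}

In \cite{Mah} Mahanta constructed a stable $\infty$-category of noncommutative spectra $\pNSp$ and studied its colocalizations $\pNSp[\cpt^{-1}]$ and $\pNSp[\cZ^{-1}]$ with respect to the compact operators and the Jiang--Su algebra. He embedded the Kasparov category $\KKcat$ in the homotopy category of $\ikk=\pNSp[\cpt^{-1}]^\op$ and deduced that $\KKcat$ is topological. His {\em algebraization problem} asks for algebraic descriptions of such homotopy categories. For the bootstrap category $\uct\subset\ikk$ he obtained an additive equivalence $(\h\uct)^\op\simeq D(\ZZ[u,u^{-1}])$ and left open whether it is exact (Theorem 3.4 and Remark 3.5 of \cite{Mah}). For $\pNSp[\cZ^{-1}]$ the graded endomorphism ring of the unit remained unknown.

The exactness question concerns the derived category $D(\KU)$ of periodic complex $\K$-theory and was also raised by Bentmann \cite{Ben}. The additive equivalence $D(\KU)\simeq D(\pi_*\KU)$ goes back to Bousfield, Franke, Wolbert, and Greenlees \cite{Bou,Fra,Wol,Gre} (see also \cite{Pat1}). The best previous result known to us is due to Patchkoria \cite{Pat2}. He obtained an exact equivalence after localization at an odd prime and stated the $2$-local and integral cases as open problems. The general exactness theorems of \cite{Pat2,PatPst} require sparser homotopy groups than those of $\KU$. Outside the bootstrap category the $\infty$-categorical foundations have been developed much further \cite{LanNik,BEL,BunDue}, but to our knowledge it has not been decided whether $\KKcat$ is algebraic. The usual obstruction, Schwede's $n$-order, is infinite for modules over any $\KU$-algebra (see \cite{SchTop,Ben}).

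We settle these questions. {\em The two colocalizations are equal, their bootstrap category is algebraic, and their full homotopy category is not.}

In Section \ref{Boot} we treat any presentable stable $\infty$-category with a compact generator whose graded endomorphism ring $R$ is even and hereditary. We show that its homotopy category is equivalent to $D(R)$ as a triangulated category (see Theorem \ref{Exact}). The point is that all distinguished triangles are specializations of a single universal one. This yields the exact form of Mahanta's theorem and the algebraicity of the UCT class (see Corollary \ref{BootAlg}).

In Section \ref{Obs} we give a criterion for a triangulated category not to be algebraic (see Theorem \ref{Criterion}). For a finite group $G$ the first $k$-invariant of $\K$-theory attaches a class in $\Ext^4_{\ZZ G}(L,L/2)$ to each $G$-lattice $L$. Under the hypotheses of the criterion, a model by chain complexes would force all these classes to come from one Hochschild class. This is impossible for the affine group of $\FF_2^5$.

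In Section \ref{Kaz} we verify the criterion in $\KKcat$. Skandalis \cite{Ska} used Kazhdan projections in maximal tensor products to find $C^*$-algebras outside the UCT class. From such projections we build a homology theory whose odd part vanishes on all von Neumann algebras (see Theorem \ref{Even}). Evaluating it on a separable subalgebra of a group factor we conclude that neither $\KKcat$ nor $\h\ikk$ is algebraic (see Theorem \ref{NonAlg}).

In Section \ref{Zcoloc} we prove that $\pNSp[\cZ^{-1}]=\pNSp[\cpt^{-1}]$ (see Theorem \ref{ZK}). The closest earlier results are those of \cite{MahLoc} on colocalizations with respect to purely infinite strongly self-absorbing $C^*$-algebras. Our obstruction is $2$-primary, and Remark \ref{Open} records what it does not decide.

\medskip
\noindent
{\bf Notations and conventions:} We write $\prot$ for the maximal $C^*$-tensor product and abbreviate {\em completely positive} to {\em cp}. For a stable $\infty$-category $\cC$ we write $\h\cC$ for the homotopy category, $[X,Y]$ for its morphism groups, and $\map(X,Y)$ for the mapping spectra. A triangulated category is {\em algebraic} if it is exactly equivalent to a full triangulated subcategory of the homotopy category of chain complexes over an additive category. This is the same as having a differential graded enhancement (see Section 7.5 of \cite{Kra} and \cite{SchAlg}). The property passes to opposite categories and to full triangulated subcategories. For a graded ring $R$ we denote by $D(R)$ the derived category of differential graded $R$-modules. Modules are right modules. A {\em $G$-lattice} is a $\ZZ G$-module that is free of finite rank over $\ZZ$.

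\section{Bootstrap category in $\ikk$}\label{Boot}

Throughout this section $\cC$ is a presentable stable $\infty$-category with a compact generator $S$. We set $\pi_*X=[\Sigma^*S,X]$ and $R=\pi_*S$. We assume that $R$ is {\em even and hereditary}, i.e., it is concentrated in even degrees and graded submodules of projective graded $R$-modules are projective. The shift of graded modules is normalized by $\pi_*\Sigma X=(\pi_*X)[1]$.

\subsection{The additive equivalence}
We recall the known description of $\h\cC$ as an additive category (see \cite{Wol,Gre} and Section 5 of \cite{Pat1}). Every projective graded module is of the form $\pi_*P$, and for such $P$ one has $[P,Y]=\Hom_R(\pi_*P,\pi_*Y)$. Resolutions of length one then show that every graded module is realized in $\cC$ and that there is a natural exact sequence
\[0\to\Ext^1_R((\pi_*X)[1],\pi_*Y)\to[X,Y]\to\Hom_R(\pi_*X,\pi_*Y)\to0.\]
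A morphism $f$ with $\pi_*f=0$ corresponds to the class $e(f)$ of the extension
\[0\to\pi_*Y\to\pi_*\cone(f)\to(\pi_*X)[1]\to0.\]

Consequently every object decomposes as $X=X^0\oplus X^1$, where $X^0$ has even and $X^1$ has odd homotopy groups. We call an object with a chosen decomposition {\em split}, and we replace $\h\cC$ by the equivalent category of split objects and all morphisms between them. The suspension is split by $(\Sigma X)^\epsilon=\Sigma X^{1-\epsilon}$. A morphism is a sum $f=f'+f''$ of a diagonal and an off-diagonal part. For reasons of parity $f'$ is determined by $\pi_*f$, and $\pi_*f''=0$. In particular, a composite of two off-diagonal morphisms vanishes.

Let $\Mat(R)$ be the category whose objects are the graded $R$-modules and whose morphisms $M\to M'$ are the pairs $(\phi,e)\in\Hom_R(M,M')\oplus\Ext^1_R(M[1],M')$. Composition and suspension are given by
\[(\phi',e')(\phi,e)=(\phi'\phi,\ \phi'_*e+\phi[1]^*e'),\qquad \Sigma M=M[1],\qquad\Sigma(\phi,e)=(\phi[1],-e[1]).\]
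Then $X\mapsto\pi_*X$, $f\mapsto(\pi_*f,e(f''))$ is an additive equivalence $\Pi:\h\cC\to\Mat(R)$. Rotating a triangle three times shows that $e(\Sigma f'')=-e(f'')[1]$, so that $\Pi\Sigma=\Sigma\Pi$. We shall use two rules, the second of which also follows by rotation.
\begin{enumerate}
\item[(R1)] If $f$ is diagonal, then $\Pi f=(\pi_*f,0)$.
\item[(R2)] Let $U\to V\to W\overset{\partial}{\to}\Sigma U$ be a distinguished triangle with $\pi_*U\to\pi_*V$ injective. Then $\Pi\partial=(0,e[1])$, where $e$ is the class of $0\to\pi_*U\to\pi_*V\to\pi_*W\to0$.
\end{enumerate}

\subsection{A universal triangle}
A {\em datum} in a stable $\infty$-category consists of morphisms
\[P_1\overset{a}{\to}P_2\overset{b}{\to}P_3\overset{c}{\to}P_4,\qquad t:\Sigma P_1\to P_4,\]
subject to no relation. Let $P_5$ be the pushout of $\Sigma a:\Sigma P_1\to\Sigma P_2$ and $t$. We obtain a chain $P_1\to\cdots\to P_5$. Writing $P_j/P_i$ for its cofibers we set
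\[X=P_3/P_1,\qquad Y=P_4/P_2,\qquad Z=P_5/P_3.\]
Consider the following six morphisms. The unlabelled arrows are the canonical maps between colimits and $\partial$ denotes a connecting map.
\begin{align*}
f_0&:X\to P_3/P_2\to Y, & f_1&:X\overset{\partial}{\to}\Sigma P_1\overset{t}{\to}P_4\to Y,\\
g_0&:Y\to P_4/P_3\to Z, & g_1&:Y\overset{\partial}{\to}\Sigma P_2\to P_5\to Z,\\
h_0&:Z\to P_5/P_4\simeq\Sigma(P_2/P_1)\to\Sigma X, & h_1&:Z\overset{\partial}{\to}\Sigma P_3\to\Sigma X.
\end{align*}

\begin{lem}\label{Univ}
There are integers $m_0,m_1,n_0,n_1$ such that, for every datum in every presentable stable $\infty$-category, the following triangle is distinguished:
\begin{equation}\label{Tri}
X\xrightarrow{f_0+f_1}Y\xrightarrow{m_0g_0+m_1g_1}Z\xrightarrow{n_0h_0+n_1h_1}\Sigma X.
\end{equation}
\end{lem}

\begin{proof}
Let $\cU$ be the stable $\infty$-category of modules over the free spectral category on four objects with edges $a,b,c$ of degree $0$ and an edge $t$ of degree $1$. The representable modules form a datum in $\cU$, and by freeness any other datum is its image under an exact functor. Hence it suffices to work in $\cU$. There $\map(P_i,P_j)=0$ for $i>j$. For $i\leqslant j$ it is the sphere spectrum $\Sph$, generated by the evident composite, with one exception: $\map(P_1,P_4)=\Sph\oplus\Sigma\Sph$, generated by $cba$ and $t$.

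We first identify the cone of $f=f_0+f_1$. The restriction of $f$ to $P_3$ is $P_3\overset{c}{\to}P_4\to Y$. Its cone is that of $(cb,c):P_2\oplus P_3\to P_4$. An automorphism of $P_2\oplus P_3$ turns this map into $(0,c)$, so the cone is $\Sigma P_2\oplus P_4/P_3$. The octahedral axiom for $P_3\to X\to Y$ now exhibits $\cone(f)$ as the cone of a map $\Sigma P_1\to\Sigma P_2\oplus P_4/P_3$. Since $\map(P_1,P_4/P_3)=\Sigma\Sph$, this map is $(\mu\,\Sigma a,\nu\, t)$ for some integers $\mu,\nu$.

To determine them we specialize to two data in spectra. If $a=\id_\Sph$ and $P_3=P_4=0$, then $f=f_0$ is invertible, whence $\mu=\pm1$. If $t=\id_{\Sigma\Sph}$ and $P_2=P_3=0$, then $f=f_1$ is invertible, whence $\nu=\pm1$. Thus $\cone(f)$ is equivalent to the pushout of $\Sigma P_2\leftarrow\Sigma P_1\to P_4/P_3$, which is $Z$.

It remains to show that $g_0,g_1$ generate $[Y,Z]$ and that $h_0,h_1$ generate $[Z,\Sigma X]$. Consider the exact sequences
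\[[\Sigma P_2,Z]\to[Y,Z]\to[P_4,Z],\qquad[\Sigma P_3,\Sigma X]\to[Z,\Sigma X]\to[P_5,\Sigma X].\]
The group $[\Sigma P_2,Z]$ is generated by the canonical map, because $\map(P_2,P_1)$ and $\map(P_2,P_4/P_3)$ vanish. The same holds for $[P_4,Z]$ and $[\Sigma P_3,\Sigma X]$, because $\map(P_i,P_j)=0$ for $4\geqslant i>j$. Finally $\map(P_1,X)$ and $\map(P_4,X)$ vanish, so that $[P_5,\Sigma X]\cong[\Sigma P_2,\Sigma X]$ is generated by the map induced by $\Sigma b$. The generators of the two left hand groups are sent to $g_1$ and $h_1$. The generators of the two right hand groups are the images of $g_0$ and $h_0$. The assertion follows.
\end{proof}

\begin{thm}\label{Exact}
Let $\cC$ be a presentable stable $\infty$-category with a compact generator whose graded endomorphism ring $R$ is even and hereditary. Then there is an exact equivalence $\h\cC\simeq D(R)$ that identifies $\pi_*$ with homology. In particular, $D(\KU)$ and $D(\ZZ[u,u^{-1}])$, with $\deg(u)=2$, are equivalent as triangulated categories.
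\end{thm}

\begin{proof}
The equivalence $\Pi$ transports the triangulation of $\h\cC$ to $\Mat(R)$. The $\infty$-category of differential graded $R$-modules satisfies the same hypotheses as $\cC$, so it suffices to show that the transported triangulation is independent of $\cC$. Two distinguished triangles on the same morphism are isomorphic. Hence we need only complete each $(\phi,e):M\to M'$ to one triangle that is distinguished for every $\cC$.

Since $R$ is hereditary, $\Ext^1_R(\coker\phi,M)\to\Ext^1_R(\coker\phi,\im\phi)$ is surjective. Lifting the class of $M'$ gives a module $E\supset M$ and a surjection $E\to M'$ that extends $\phi$ and has kernel $\ker\phi$. Choose a projective module $Q_4$ mapping onto $E$. Let $Q_1\subset Q_2\subset Q_3\subset Q_4$ be the preimages of $0\subset\ker\phi\subset M\subset E$. They are projective, and $\phi$ is the canonical map $Q_3/Q_1\to Q_4/Q_2$. The class $e$ is the pushout of $0\to Q_1[1]\to Q_3[1]\to M[1]\to0$ along some map $Q_1[1]\to M'$. We lift this map to $\tau:Q_1[1]\to Q_4$. None of these choices involves $\cC$.

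Now realize the even and odd parts of the chain $(Q_i)$ separately by chains $(P_i^0)$ and $(P_i^1)$ in $\cC$. Realize $\tau$ by maps $\Sigma P_1^{1-\epsilon}\to P_4^\epsilon$ and take direct sums to obtain a datum. Each colimit that defines $P_5,X,Y,Z$ is then the direct sum of a colimit of even objects and a colimit of odd objects. The maps $\Sigma a$ and $P_i\to P_j$ are injective on homotopy groups. Hence $Q_5:=\pi_*P_5$ is the pushout of $Q_2[1]\leftarrow Q_1[1]\to Q_4$, and $\pi_*(P_j/P_i)=Q_j/Q_i$. In particular, all these objects are split, and $t$ and the canonical maps between colimits are diagonal. By (R1) their images under $\Pi$ are the corresponding maps of modules. By (R2) the images of the three maps $\partial$ are given by the extensions $0\to Q_i\to Q_{i+2}\to Q_{i+2}/Q_i\to0$ for $i=1,2,3$.

Therefore the image of \eqref{Tri} under $\Pi$ depends only on $(Q_i)$ and $\tau$. Its first map is $(\phi,e)$, and it is distinguished by Lemma \ref{Univ}.
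\end{proof}

\begin{cor}\label{BootAlg}
\leavevmode
\begin{enumerate}
\item There is an exact equivalence $(\h\uct)^\op\simeq D(\ZZ[u,u^{-1}])$.
\item The UCT class in $\KKcat$ is exactly equivalent to the full subcategory of $D(\ZZ[u,u^{-1}])$ of objects with countable homology.
\end{enumerate}
In particular, both categories are algebraic.
\end{cor}

\begin{proof}
By construction $(\uct)^\op$ is presentable and stable with a compact generator, whose graded endomorphism ring is $\ZZ[u,u^{-1}]$ (see Section 3 of \cite{Mah}). This gives (1). The $\K$-theory spectrum identifies the UCT class of \cite{RosSch} with the full triangulated subcategory of $D(\KU)$ of modules with countable homotopy groups (see \cite{DEKM} and Section 2 of \cite{BunDue}). This gives (2).
\end{proof}

\begin{rem}
Theorem \ref{Exact} also covers $\KU_{(2)}$ and the connective Morava $\K$-theory $k(1)$ at the prime $2$, both of which are excluded in \cite{Pat2}. For $\KU$ it cannot be improved to an equivalence of $\infty$-categories, since $\Omega^\infty\KU$ is not a product of Eilenberg--Mac Lane spaces.
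\end{rem}

\section{An obstruction to algebraicity}\label{Obs}

Let $\ku$ be connective complex $\K$-theory with Bott element $u$. For a finite group $G$ we set $\cM_G=\Fun(BG,\Mod_\ku)$ and regard the homotopy groups of its objects as right $\ZZ G$-modules. An object $U$ is {\em free} if it is a finite sum of copies of $\ku[G]$. In this case $[\Sigma^nU,Y]=\Hom_{\ZZ G}(\pi_0U,\pi_nY)$ for all $Y$. We call $X$ {\em admissible} if $\pi_1X=0$ and $u:\pi_0X\to\pi_2X$ is bijective. Free objects are admissible.

\subsection{The obstruction class of a lattice}

\begin{defn}
A {\em tower} in $\h\cM_G$ consists of admissible objects $X_0,X_1,X_2$ and distinguished triangles
\[X_1\to X_0\to Y_1\to\Sigma X_1,\qquad\Sigma X_2\to Y_1\to Y_2\to\Sigma^2X_2.\]
Its {\em complex} is $\pi_0X_2\overset{d_2}{\to}\pi_0X_1\overset{d_1}{\to}\pi_0X_0$, where $d_2$ is induced by $\Sigma X_2\to Y_1\to\Sigma X_1$.
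\end{defn}

The first triangle gives $\pi_1Y_1\cong\ker d_1$ and, using $u$, also $\pi_2Y_1\cong\coker d_1$. The second one then gives an extension of $\ZZ G$-modules, natural in the tower,
\begin{equation}\label{TowerExt}
0\to\coker d_1\to\pi_2Y_2\to\ker d_2\to0.
\end{equation}
We call a tower {\em free} if the $X_i$ are free. Since $\pi_1Y_1\cong\ker d_1$, every three term complex of finitely generated free $\ZZ G$-modules is the complex of a free tower.

\begin{lem}\label{Lift}
Every chain map from the complex of a free tower to the complex of another tower is induced by a morphism of towers. Hence it extends to a morphism between the extensions \eqref{TowerExt}.
\end{lem}

\begin{proof}
Realize the chain map by maps $X_i\to X_i'$. They commute with $X_1\to X_0$ and $X_1'\to X_0'$ because $X_1$ is free. Complete them by $Y_1\to Y_1'$ to a morphism of triangles. The two resulting maps $\Sigma X_2\to Y_1'$ agree, because $X_2$ is free and $\pi_1Y_1'$ embeds in $\pi_0X_1'$. Now complete once more by $Y_2\to Y_2'$.
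\end{proof}

Let $L$ be a $G$-lattice and choose a free tower whose complex is the beginning of a free resolution of $L$. Then $\ker d_2$ is a third syzygy $\Omega^3L$, and \eqref{TowerExt} is an element of $\Ext^1_{\ZZ G}(\Omega^3L,L)=\Ext^4_{\ZZ G}(L,L)$. We denote its reduction modulo $2$ by
\[\kappa_G(L)\in\Ext^4_{\ZZ G}(L,L/2).\]
By Lemma \ref{Lift} it is independent of the choices and satisfies $\phi_*\kappa_G(L)=\phi^*\kappa_G(L')$ for every $\phi:L\to L'$. It is compatible with restriction to subgroups, since free towers restrict to free towers.

Realizability obstructions of this kind are studied in \cite{BKS,Sag}. The next proof adapts the method by which Carlsson \cite{Car} and Benson--Habegger \cite{BenHab} produced counterexamples to Steenrod's problem on equivariant Moore spaces.

\begin{prop}\label{Nonzero}
Let $V=\FF_2^5$. There is a $V$-lattice $L$ with $\kappa_V(L)\neq0$.
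\end{prop}

\begin{proof}
Let $x,y,z,w$ be four of the five generators of the polynomial ring $H^*(V;\FF_2)$. Let $\zeta\in H^4(V;\ZZ)$ be the integral Bockstein of $xyz+w^3$. Its reduction is
\[\bar\zeta=xyz(x+y+z)+w^4.\]
The Cartan formula gives $\Sq^3\bar\zeta=xyz(x+y+z)(x+y)(y+z)(z+x)$. This polynomial is nonzero and does not involve $w$, so it is not divisible by $\bar\zeta$.

Let $0\to\ZZ\overset{\iota}{\to}L\to\Omega^3\ZZ\to0$ be an extension of lattices that represents $\zeta$. Then $\iota_*\zeta=0$. Write $m\in H^0(V;L/2)$ for the reduction of $\iota(1)$. By dimension shifting there are exact sequences
\begin{gather}
H^3(V;\FF_2)\overset{m}{\to}H^3(V;L/2)\to\FF_2\overset{\bar\zeta}{\to}H^4(V;\FF_2),\label{Seq1}\\
H^3(V;\FF_2)\overset{\bar\zeta}{\to}H^7(V;\FF_2)\overset{m}{\to}H^7(V;L/2).\label{Seq2}
\end{gather}

Suppose that $\kappa_V(L)=0$ and choose a free tower for $L$. The object $Y_2$ is connective with $\pi_0Y_2=L$ and $\pi_1Y_2=0$. By assumption the reduction $L\to L/2$ extends to a $V$-linear map $\pi_2Y_2\to L/2$. Composing it with the first $k$-invariant of $Y_2$ in $\cM_V$ we obtain a map of Eilenberg--Mac Lane objects
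\[\delta:HL\to\Sigma^3H(L/2)\quad\text{in }\cM_V.\]

Consider the cofiber sequence $\ku\to H\ZZ\to\Sigma^3\ku$ with trivial action. The composite $q:H\ZZ\to\Sigma^3\ku\to\Sigma^3H\FF_2$ is the reduction of the first $k$-invariant $\beta\Sq^2$ of $\ku$. Hence it is reduction modulo $2$ followed by $\Sq^3$. Maps $\ku\to\Sigma^jH(L/2)$ in $\cM_V$ correspond to classes in $H^j(V;L/2)$, and each one factors through the $H\FF_2$-linear map $H\FF_2\to\Sigma^jH(L/2)$ defined by that class. The cofiber sequence therefore shows that
\[\delta\circ\iota=m_3\circ\mathrm{red}+m_0\circ q\]
for some $m_j\in H^j(V;L/2)$, where $\mathrm{red}:H\ZZ\to H\FF_2$ is the reduction. If we forget the action, the first summand vanishes. Moreover, $\iota(1)$ is then represented by a map $\ku\to Y_2$, and the naturality of $k$-invariants gives $\delta\circ\iota=m\circ q$. As $q\neq0$ we find that $m_0=m$.

Now we evaluate $\delta\circ\iota$ on $\zeta$. Since $\iota_*\zeta=0$ we get
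\[0=\bar\zeta\cdot m_3+\Sq^3\bar\zeta\cdot m\quad\text{in }H^7(V;L/2).\]
The last map in \eqref{Seq1} is injective, so $m_3=c\cdot m$ for some $c\in H^3(V;\FF_2)$. By \eqref{Seq2} the polynomial $c\bar\zeta+\Sq^3\bar\zeta$ is divisible by $\bar\zeta$, which is a contradiction.
\end{proof}

\subsection{Hochschild classes and the criterion}
For the rest of the article we fix
\[V=\FF_2^5,\qquad G=V\rtimes\GL(V).\]
A class $o\in\HH^4(\ZZ G,\FF_2G)$ is represented by a cocycle on the bimodule bar resolution of $\ZZ G$. For a $G$-lattice $L$, applying $L\otimes_{\ZZ G}-$ to this cocycle gives a class $L\otimes o\in\Ext^4_{\ZZ G}(L,L/2)$.

\begin{prop}\label{NotHH}
There is no $o\in\HH^4(\ZZ G,\FF_2G)$ such that $\kappa_G(L)=L\otimes o$ for all $G$-lattices $L$.
\end{prop}

\begin{proof}
Suppose that $o$ is such a class. As a $\ZZ V$-bimodule $\ZZ G$ is the direct sum of $\ZZ V$ and $\ZZ[G\setminus V]$. Restricting $o$ and taking the component from $\ZZ V$ to $\FF_2V$ gives $o_V\in\HH^4(\ZZ V,\FF_2V)$. Let $L$ be any $V$-lattice and set $L'=L\otimes_{\ZZ V}\ZZ G$. Then $L$ is a direct summand of the restriction of $L'$ to $V$. Restrict the identity $\kappa_G(L')=L'\otimes o$ to $V$ and take the component from $L$ to $L/2$. By the naturality of $\kappa$ the result is $\kappa_V(L)=L\otimes o_V$. In view of Proposition \ref{Nonzero} it suffices to show that $o_V=0$.

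We have $\HH^4(\ZZ G,\FF_2G)=H^4(G;\FF_2G)$, with $G$ acting on the coefficients by conjugation. In these terms $o\mapsto o_V$ is the $G$-equivariant projection $\FF_2G\to\FF_2V$ followed by restriction to the normal subgroup $V$. Thus
\[o_V=\sum_{v\in V}o_v\otimes v\in H^4(V;\FF_2)\otimes\FF_2V\]
is $\GL(V)$-invariant. Hence each $o_v$ is a quartic form in $x_1,\dots,x_5$ that is invariant under the stabilizer of $v$. Choose coordinates so that $x_2,\dots,x_5$ vanish on $v$, and fix $i$. The stabilizer contains the substitutions $x_i\mapsto x_i+\ell$, where $\ell$ lies in the span of the $x_j$ with $j\neq1,i$. The form $o_v-o_v|_{x_i=0}$ is invariant under these substitutions and divisible by $x_i$. So it is divisible by at least eight distinct linear forms $x_i+\ell$, and hence it vanishes. Therefore $o_v$ involves none of the variables, i.e., $o_v=0$.
\end{proof}

\begin{thm}\label{Criterion}
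Let $\cT$ be a triangulated category, $F:\cT\to\h\cM_G$ an exact functor, and $A\in\cT$ an object with a homomorphism $G\to\Aut_\cT(A)$. Thus $W=\pi_0F(A)$ is a $\ZZ G$-bimodule. Suppose that
\begin{enumerate}
\item $F(A)$ is admissible, and
\item there are bimodule maps $i:\ZZ G\to W$ and $r:W\to\FF_2G$ whose composite is reduction modulo $2$.
\end{enumerate}
Then $\cT$ is not algebraic.
\end{thm}

\begin{proof}
Suppose that $\cT$ is a full triangulated subcategory of a homotopy category of complexes. Represent the action of $g\in G$ by a chain map $a_g:A\to A$, and choose nullhomotopies $k_{g,g'}$ of $a_{gg'}-a_ga_{g'}$. For a $G$-lattice $L$ set $B_n(L)=L\otimes\ZZ[G^n]\otimes A$, which is a finite sum of copies of $A$. The formulas of the bar construction
\begin{align*}
d_1(l\otimes[g]\otimes x)&=lg\otimes x-l\otimes a_gx,\\
d_2(l\otimes[g|g']\otimes x)&=lg\otimes[g']\otimes x-l\otimes[gg']\otimes x+l\otimes[g]\otimes a_{g'}x
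\end{align*}
define chain maps $B_2(L)\to B_1(L)\to B_0(L)$. On the summand $[g|g']$ the composite $d_1d_2$ is $\id_L\otimes(a_{gg'}-a_ga_{g'})$. Hence the maps $\id_L\otimes k_{g,g'}$ form a nullhomotopy of $d_1d_2$. Together with $d_2$ it defines a chain map $\Sigma B_2(L)\to\Psi_1(L):=\cone(d_1)$, whose mapping cone we denote by $\Psi_2(L)$. All these complexes are additive functors of $L$, and all the chain maps are strictly natural in $L$. This is the only place where algebraicity is used.

Applying $F$ to the two mapping cone triangles gives a tower that depends functorially and additively on $L$. Its complex $C(L;W)$ consists of the terms $L\otimes\ZZ[G^n]\otimes W$, $n\leqslant2$, of the bar complex. Write $\Omega(L;W)$ for the kernel of $d_2$ in $C(L;W)$. Then \eqref{TowerExt} is an extension of additive functors of $L$,
\[0\to L\otimes_{\ZZ G}W\to\pi_2F\Psi_2(L)\to\Omega(L;W)\to0.\]
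We pull it back along the map induced by $i$ and push it out along the map induced by $r$. The result is an extension of additive functors
\begin{equation}\label{NatExt}
0\to L/2\to E(L)\to\Omega(L;\ZZ G)\to0.
\end{equation}
The complex $C(L;\ZZ G)$ is the beginning of a free resolution of $L$. Lemma \ref{Lift}, applied to $C(L;i):C(L;\ZZ G)\to C(L;W)$, and hypothesis (2) show that \eqref{NatExt} represents $\kappa_G(L)$.

For $L=\ZZ G$ functoriality makes \eqref{NatExt} an extension of bimodules
\begin{equation}\label{BimExt}
0\to\FF_2G\to E(\ZZ G)\to\Omega\to0,
\end{equation}
where $\Omega$ is the third syzygy in the bimodule bar resolution of $\ZZ G$. Let $o\in\HH^4(\ZZ G,\FF_2G)$ be its class. The bar resolution is split exact as a complex of left modules. Hence $\Omega$ is projective as a left module, and $L\otimes_{\ZZ G}\Omega\cong\Omega(L;\ZZ G)$. In particular, \eqref{BimExt} stays exact after applying $L\otimes_{\ZZ G}-$ and then represents $L\otimes o$. Each $l\in L$ is a module map $\ZZ G\to L$. By additivity these maps assemble to a morphism from the tensored extension to \eqref{NatExt}, which is the canonical isomorphism on both outer terms. Thus $\kappa_G(L)=L\otimes o$ for all $L$, contradicting Proposition \ref{NotHH}.
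\end{proof}

\begin{ex}
Taking $A=\KU[G]$ shows that $\h\Fun(BG,\Mod_\KU)$ is not algebraic, although $\h\Mod_\KU$ is algebraic by Theorem \ref{Exact}.
\end{ex}

\section{Kazhdan projections and the Kasparov category}\label{Kaz}

In this section $C^*$-algebras need not be separable. Let $N$ be a countable group with property (T), and set $A[N]=A\prot C^*(N)$. Recall that the {\em Kazhdan projection} of $C^*(N)$ acts in every unitary representation as the projection onto the invariant vectors. Let $p\in C^*(N)[N]$ be its image under $g\mapsto g\otimes g$. Thus
\begin{equation}\label{Absorb}
(1\otimes g)p=(g^{-1}\otimes1)p\qquad(g\in N).
\end{equation}
Moreover, $p$ is fixed by $\alpha\otimes\alpha$ for every $\alpha\in\Aut(N)$. We use freely that $\prot$ is functorial for cp maps and preserves extensions and inductive limits.

\subsection{The Kazhdan ideal}

\begin{defn}
The {\em Kazhdan ideal} $I(A)\subset A[N]$ is the closed linear span of the elements $(\phi\otimes\id)(p)$, where $\phi:C^*(N)\to A$ runs through all cp maps.
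\end{defn}

\begin{prop}\label{Ideal}
\leavevmode
\begin{enumerate}
\item $I(A)$ is an ideal of $A[N]$. It is invariant under $\id\otimes\alpha$ for $\alpha\in\Aut(N)$.
\item If $\psi:A\to B$ is cp, then $(\psi\otimes\id)(I(A))\subset I(B)$.
\item If $C$ is nuclear, then $I(A\prot C)=I(A)\prot C$.
\item The functor $I$ preserves semisplit extensions.
\end{enumerate}
\end{prop}

\begin{proof}
By polarization the linear span of the cp maps $C^*(N)\to A$ is stable under $\phi\mapsto a\phi(g^{-1}\,\cdot\,)$ for $a\in A$ and $g\in N$. By \eqref{Absorb} this operation multiplies $(\phi\otimes\id)(p)$ on the left by $a\otimes g$. Since $I(A)$ is self-adjoint, it is an ideal. Its invariance follows from $(\phi\otimes\alpha)(p)=(\phi\alpha^{-1}\otimes\id)(p)$. This proves (1), and (2) is clear.

Applying (2) to the maps $a\mapsto a\otimes c$ with $c\geqslant0$ gives $I(A)\prot C\subset I(A\prot C)$. Conversely, $\id_C$ is a pointwise limit of cp contractions $T$ of finite rank. Slice maps $A\prot C\to A$ are linear combinations of cp maps. Hence by (2) each $T$ sends $I(A\prot C)$ into the algebraic tensor product of $I(A)$ and $C$. Passing to the limit proves (3).

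Let $0\to J\to A\to B\to0$ be semisplit. By (2) a cp contractive section induces one for $I(A)\to I(B)$. The map $I(J)\to I(A)$ is injective because $J[N]\subset A[N]$. An element $x$ in the kernel of $I(A)\to I(B)$ lies in $J[N]$. So it is the limit of $(e_\lambda\otimes1)x(e_\lambda\otimes1)$ for an approximate unit $(e_\lambda)$ of $J$. These elements belong to $I(J)$ by (2), which proves (4).
\end{proof}

\subsection{The case of von Neumann algebras}
We need two known facts about an action of $N$ on a von Neumann algebra.
\begin{enumerate}
\item[(F1)] Every invariant state is a weak$^*$ limit of normal invariant states. This uses property (T) and is due to Li--Ng \cite{LiNg} (see also \cite{DSV}).
\item[(F2)] If the normal invariant states form a faithful family, then the $\sigma$-weakly closed convex hull of every orbit contains a fixed point. This is the ergodic theorem of Kov\'acs--Sz\H{u}cs \cite{KovSzu}.
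\end{enumerate}

\begin{lem}\label{Corner}
Let $\cP$ be a von Neumann algebra, $\theta:N\to U(\cP)$ a homomorphism, and $p_\theta=(\theta\otimes\id)(p)$. Then $p_\theta\cP[N]p_\theta$ is $*$-isomorphic to a (possibly zero) von Neumann algebra.
\end{lem}

\begin{proof}
Let $N$ act on $\cP$ by conjugation through $\theta$, with fixed point algebra $\cP^N$. Consider the unital cp map
\[\Phi:\cP\to p_\theta\cP[N]p_\theta,\qquad\Phi(x)=p_\theta(x\otimes1)p_\theta.\]
By \eqref{Absorb} it is constant on orbits and has dense image. It is multiplicative on $\cP^N$, since $\cP^N\otimes1$ commutes with $p_\theta$.

Let $z\in\cP^N$ be the supremum of the supports of the normal invariant states. The unitaries of $\cP^N$ permute these states, so $z$ is central in $\cP^N$. Given $x\in\cP$, apply (F2) to $zxz\in z\cP z$. We obtain $x'\in\cP^Nz$ such that $\omega(x)=\omega(x')$ for every normal invariant state $\omega$. By (F1) this equality holds for every invariant state, in particular for the composite of $\Phi$ with any state of $p_\theta\cP[N]p_\theta$. Hence $\Phi(x)=\Phi(x')$. Thus the $*$-homomorphism $\Phi:\cP^Nz\to p_\theta\cP[N]p_\theta$ has dense image, and so it is surjective.

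To prove injectivity put $\cP$ in standard form with conjugation $J$, and represent $\cP[N]$ by $x\otimes g\mapsto xJ\theta(g)J$. The vector in the positive cone that represents a normal invariant state $\omega$ is fixed by all $\theta(g)J\theta(g)J$, and hence by $p_\theta$. If $x\in\cP^Nz$ and $\Phi(x)=(x\otimes1)p_\theta=0$, it follows that $\omega(x^*x)=0$ for all such $\omega$. Therefore $x=xz=0$.
\end{proof}

\begin{thm}\label{Even}
For every von Neumann algebra $M$ we have $\K_1(I(M))=0$.
\end{thm}

\begin{proof}
We dilate all cp maps $\phi:C^*(N)\to M$ simultaneously. Let $M\subset B(\cH)$. The GNS construction provides a Hilbert $M$-module $\cE_\phi$, a unitary representation $\theta_\phi$ of $N$ on it, and a vector $\xi_\phi$ with $\phi(x)=\langle\xi_\phi,\theta_\phi(x)\xi_\phi\rangle$. The commutant $M'$ acts normally on
\[\cH\oplus\bigoplus_\phi\cE_\phi\otimes_M\cH.\]
Let $\cP$ be the commutant of this action and let $e\in\cP$ be the projection onto the first summand, so that $e\cP e=M$. The representation $\theta=1\oplus\bigoplus_\phi\theta_\phi\otimes1$ takes values in $\cP$. The operators $v_\phi:\eta\mapsto\xi_\phi\otimes\eta$ lie in $\cP e$ and satisfy $\phi=v_\phi^*\theta(\cdot)v_\phi$.

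Compression by $e$ is a cp retraction of $\cP$ onto $M$, so $M[N]=(e\otimes1)\cP[N](e\otimes1)$. Consider $X=(e\otimes1)\cP[N]p_\theta$. By \eqref{Absorb} the elements $(ex\otimes1)p_\theta$ with $x\in\cP$ are dense in $X$. The maps $ex\theta(\cdot)x^*e$ are precisely the cp maps $C^*(N)\to M$. Hence the closed span of $XX^*$ is $I(M)$. The closed span $B$ of $X^*X$ is an ideal of $p_\theta\cP[N]p_\theta$. Thus $X$ is a Morita equivalence between $I(M)$ and $B$, and $\K_1(I(M))\cong\K_1(B)$ (see \cite{Exe} for Morita invariance without countability assumptions).

By Lemma \ref{Corner} $B$ is a norm closed ideal in a von Neumann algebra. Its projections $f$ form a directed set and an approximate unit. So $B$ is the inductive limit of the von Neumann algebras $fBf$, all of which have trivial $\K_1$.
\end{proof}

\subsection{A separable $C^*$-algebra with an action of $G$}
Recall that $G=V\rtimes\GL(V)$. From now on let
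\[N=\prod_{s\in G}\mathrm{SL}_3(\ZZ).\]
This group has property (T), and all its nontrivial conjugacy classes are infinite. Let $\alpha_s\in\Aut(N)$ permute the factors by left translation by $s\in G$. Let $\lambda$ and $\rho$ be the left and right regular representations on $\ell^2N$. Then $M=\lambda(N)''$ and $M'=\rho(N)''$ are II$_1$ factors. We also write $\alpha$ for the induced action of $G$ on $M$.

Let $\mathcal S$ be the set of separable $G$-invariant $C^*$-subalgebras of $M$ that contain $\lambda(N)$. For $A\in\mathcal S$ we make $\K_0(I(A))$ a $\ZZ G$-bimodule by $a\cdot x\cdot b=(\alpha_a\otimes\alpha_b^{-1})_*(x)$.

\begin{prop}\label{Retract}
For every $A\in\mathcal S$ the bimodule $\ZZ G$ is a retract of $\K_0(I(A))$.
\end{prop}

\begin{proof}
For $s\in G$ set $p_s=(\lambda\alpha_s\otimes\id)(p)\in I(A)$. Since $p$ is fixed by $\alpha_b\otimes\alpha_b$, we have $(\alpha_a\otimes\alpha_b^{-1})(p_s)=p_{asb}$. So $i(s)=[p_s]$ defines a bimodule map $i:\ZZ G\to\K_0(I(A))$.

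For $t\in G$ define a representation $\varpi_t$ of $A[N]$ on $\ell^2N$ by $\varpi_t(x\otimes g)=x\rho(\alpha_t(g))$. We claim that $\varpi_t(I(A))$ consists of compact operators. By Proposition \ref{Ideal} (1) we may assume that $t=1$. Let $\phi:C^*(N)\to A\subset M$ be cp. Take $\theta=\theta_\phi\otimes1$ and $v=v_\phi:\ell^2N\to\cE_\phi\otimes_M\ell^2N$ as in the proof of Theorem \ref{Even}. The operator $v$ is $M'$-linear. Hence $\varpi_1((\phi\otimes\id)(p))=v^*Pv$, where $P$ projects onto the vectors fixed by all $\theta(g)\rho(g)$.

For two such vectors $\eta,\eta'$ the functional $y\mapsto\langle y\eta,\eta'\rangle$ on $M'$ is normal and invariant under conjugation by $\rho(N)$. So it is tracial, and hence equal to $\langle\eta,\eta'\rangle$ times the normalized trace of $M'$. Consequently, if $(\eta_j)$ is an orthonormal basis of the range of $P$, then the vectors $\rho(g)\eta_j$ are orthonormal. Bessel's inequality gives
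\[\Tr(v^*Pv)=\sum_{g,j}|\langle v\delta_g,\eta_j\rangle|^2=\sum_{g,j}|\langle v\delta_1,\rho(g)\eta_j\rangle|^2\leqslant\|v\delta_1\|^2,\]
which proves the claim.

We can therefore define $r:\K_0(I(A))\to\ZZ G$ by $r(x)=\sum_t(\varpi_t)_*(x)\,t$, where $(\varpi_t)_*(x)\in\K_0(\cpt)=\ZZ$. The representation $\varpi_t\circ(\alpha_a\otimes\alpha_b^{-1})$ is unitarily equivalent to $\varpi_{a^{-1}tb^{-1}}$, whence $r$ is a bimodule map.

Finally, $\varpi_t(p_s)$ projects onto the square summable functions on $N$ that are invariant under the action $n\mapsto\alpha_s(g)n\alpha_t(g)^{-1}$. Its rank is the number of finite orbits. For $s=t$ the only finite orbit is $\{1\}$. For $s\neq t$ there is none. Indeed, a stabilizer of finite index would contain an element $g\neq1$ of a single factor of $N$. Then $\alpha_s(g)$ and $\alpha_t(g)$ would be conjugate, although they lie in different factors. Thus $ri=\id$.
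\end{proof}

\begin{prop}\label{Separable}
There is an $A\in\mathcal S$ with $\K_1(I(A))=0$.
\end{prop}

\begin{proof}
Every countable subset of $\mathcal S$ has an upper bound, and $M[N]=\varinjlim_{B\in\mathcal S}B[N]$. Since a cp map $C^*(N)\to M$ has separable image, we also have $I(M)=\varinjlim_{B\in\mathcal S}I(B)$. Let $J(B)\subset B[N]$ be the preimage of $I(M)$. We claim that each $B\in\mathcal S$ is contained in some $B'\in\mathcal S$ such that
\begin{enumerate}
\item[(a)] the image of $J(B)$ in $B'[N]$ lies in $I(B')$, and
\item[(b)] the map $\K_1(I(B))\to\K_1(I(B'))$ is zero.
\end{enumerate}
For $x\in J(B)$ the distance from the image of $x$ to $I(B')$ decreases to $0$ along $\mathcal S$, and so it equals $0$ for some $B'$. Applying this to a countable dense subset of $J(B)$ gives (a). The group $\K_1(I(B))$ is countable, so (b) follows from Theorem \ref{Even} and the continuity of $\K_1$.

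Choose a sequence $A_n\in\mathcal S$ with $A_{n+1}=A_n'$ in the sense of the claim, and let $A$ be the closure of its union. Then $A[N]=\varinjlim A_n[N]$. Like any ideal of an inductive limit, $I(A)$ is the inductive limit of its preimages in the $A_n[N]$. The $n$-th preimage contains $I(A_n)$ and is contained in $J(A_n)$. Hence $I(A)=\varinjlim I(A_n)$ by (a), and $\K_1(I(A))=0$ by (b).
\end{proof}

\begin{thm}\label{NonAlg}
The Kasparov category $\KKcat$ of separable $C^*$-algebras is not algebraic. Moreover:
\begin{enumerate}
\item The identity of $\KKcat$ does not factor, by exact functors, through any algebraic triangulated category.
\item Let $\cD$ be a UHF algebra of infinite type whose supernatural number is odd. Then no full triangulated subcategory of $\KKcat$ that contains all separable $\cD$-stable $C^*$-algebras is algebraic.
\item Neither $\h\ikk$ nor $\h\pNSp[\cpt^{-1}]$ is algebraic.
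\end{enumerate}
\end{thm}

\begin{proof}
We use the universal property established in \cite{LanNik} and in Theorems 1.3 and 1.5 of \cite{BEL}. Consider a functor from separable $C^*$-algebras to a stable $\infty$-category $\cC$ that preserves the zero object, is homotopy invariant and $\cpt$-stable, and sends semisplit extensions to fiber sequences. Any such functor induces an exact functor $\KKcat\to\h\cC$.

For a separable $C^*$-algebra $B$ let $G$ act on $I(B)$ by $\id\otimes\alpha$, and let $F(B)\in\Fun(BG,\Mod_\KU)$ be the $\K$-theory spectrum of $I(B)$. By Proposition \ref{Ideal} the functor $F$ has the properties just listed. Restricting scalars to $\ku$ we obtain an exact functor $F:\KKcat\to\h\cM_G$.

Let $A$ be as in Proposition \ref{Separable}, with the action $\alpha$ of $G$. Then $F(A)$ is a $\KU$-module with $\pi_1F(A)=0$, so it is admissible. Proposition \ref{Retract} and reduction modulo $2$ provide the maps $i$ and $r$ of Theorem \ref{Criterion}. Hence $\KKcat$ is not algebraic.

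Given a factorization $\KKcat\to\cT\to\KKcat$ of the identity, Theorem \ref{Criterion} applies equally to the image of $A$ in $\cT$ and the composite $\cT\to\KKcat\to\h\cM_G$. This proves (1). For (2) we replace $A$ by $A\prot\cD$. By Proposition \ref{Ideal} (3) this tensors $\pi_*F(A)$ with the subring $\K_0(\cD)$ of $\ZZ_{(2)}$, which preserves both hypotheses of Theorem \ref{Criterion}. Finally, (3) follows because $\KKcat$ is a full triangulated subcategory of $\h\ikk=\h\pNSp[\cpt^{-1}]^\op$ (see Theorem 2.4 of \cite{Mah}).
\end{proof}

\section{$\cZ$-colocalization of noncommutative spectra}\label{Zcoloc}

For a separable $C^*$-algebra $A$ let $\st(A)$ denote its suspension spectrum, viewed in $\h\pNSp^\op$. We set $S=C_0((0,1))$ and $SA=S\prot A$. The following facts are contained in Sections 1 and 2 of \cite{Mah}. The functor $\st$ is symmetric monoidal and homotopy invariant, and it sends semisplit extensions to distinguished triangles. The object $\st(S)$ is invertible. The corner embedding $e_{11}:\CC\to\cpt$ and the unit $\CC\to\cD$ of a strongly self-absorbing $C^*$-algebra make $\st(\cpt)$ and $\st(\cD)$ idempotent objects. For $A=\cpt$ or $A=\cD$ the colocalization $\pNSp[A^{-1}]$ is the essential image of tensoring with $\st(A)$. Every $*$-homomorphism that is a $\KK$-equivalence becomes invertible after tensoring with $\st(\cpt)$.

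We also need Jiang's theorem that $\cZ$-stable $C^*$-algebras are $\K$-stable (see \cite{Jia} and Section 4 of \cite{Hua}). It implies that, for $\cZ$-stable $B$, the canonical map from the homotopy classes of $*$-homomorphisms $S\to B$ to $\K_1(B)$ is bijective.

\begin{lem}\label{Factor}
The unit $\st(\CC)\to\st(\cZ)$ factors through $\st(e_{11}):\st(\CC)\to\st(\cpt)$.
\end{lem}

\begin{proof}
A nonzero $*$-homomorphism $C_0((0,1])\prot M_2\to\cZ$ yields a nonzero hereditary subalgebra $B\subset\cZ$ and an embedding $B\prot M_2\to\cZ$ with $b\otimes e_{11}\mapsto b$. The algebra $B$ is $\cZ$-stable (see Section 3 of \cite{TomWin}). It is full, so its inclusion is a $\K$-theory isomorphism. By Jiang's theorem there is a $*$-homomorphism $\sigma:S\to SB$ that is homotopic in $S\cZ$ to $x\mapsto x\otimes1$. Let $\phi$ be the composite
\[SM_2\xrightarrow{\sigma\otimes\id}SB\prot M_2\to S\cZ.\]

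Set $K_n=M_2^{\otimes n}$ and embed $K_n$ in $K_{n+1}$ by $x\mapsto x\otimes e_{11}$, so that $\varinjlim K_n=\cpt$. Define $\phi_n:SK_n\to S\cZ^{\otimes n}$ inductively. We put $\phi_0=\id_S$, and $\phi_{n+1}$ is $\phi_n\otimes\id_{M_2}$ followed by $\phi$, applied to the tensor factors $S$ and $M_2$. We regard all $\phi_n$ as maps to $S\cZ^{\otimes\infty}\cong S\cZ$. By the choice of $\sigma$ there are homotopies $\phi_t:SK_n\to S\cZ$, $t\in[n,n+1]$, from $\phi_n$ to the restriction of $\phi_{n+1}$.

Let $c_n:S\cpt\to SK_n$ be the compression and set $c_{-1}=c_0$. The cp contractions
\[\psi_t=\phi_t\circ\big((n+1-t)c_{n-1}+(t-n)c_n\big):S\cpt\to S\cZ,\qquad t\in[n,n+1],\]
form a pointwise continuous family on $[0,\infty)$. They are multiplicative on $SK_n$ for $t\geqslant n+1$, and on $SK_0=S$ for all $t$. So they form an asymptotic homomorphism. As in \cite{ConHig} we associate with it the separable $C^*$-algebra
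\[E=\{(x,f)\in S\cpt\oplus C_b([0,\infty),S\cZ)\;:\;\lim_{t\to\infty}\|f(t)-\psi_t(x)\|=0\}.\]
The projection $q:E\to S\cpt$ has the cp contractive section $x\mapsto(x,(\psi_t(x))_t)$. Its kernel $C_0([0,\infty),S\cZ)$ is contractible, whence $\st(q)$ is invertible. The section restricts to a $*$-homomorphism $j:S\to E$. If $\mathrm{ev}_0:E\to S\cZ$ is evaluation at $0$, then $qj(x)=x\otimes e_{11}$ and $\mathrm{ev}_0j(x)=x\otimes1$. Thus $\st(\mathrm{ev}_0)\circ\st(q)^{-1}$ gives the desired factorization after cancelling the invertible object $\st(S)$.
\end{proof}

\begin{thm}\label{ZK}
As full subcategories of $\pNSp$ we have
\[\pNSp[\cZ^{-1}]=\pNSp[\cpt^{-1}]=\pNSp[\Oinf^{-1}].\]
More generally, $\st(\cD)\cong\st(\cD\prot\cpt)$ for every strongly self-absorbing $C^*$-algebra $\cD$.
\end{thm}

\begin{proof}
There is a unital embedding $\cZ\to\cD$ by \cite{Win}. Hence by Lemma \ref{Factor} the unit $\st(\CC)\to\st(\cD)$ factors through $\st(\cpt)$. Tensoring with $\st(\cD)$ shows that the isomorphism $\st(\cD)\to\st(\cD\prot\cD)$ factors through $\st(\cD\prot\cpt)$. The objects $X$ for which $X\to X\otimes\st(\cpt)$ is invertible are closed under retracts and include $\st(\cD\prot\cpt)$. Therefore $\st(\cD)\cong\st(\cD\prot\cpt)$.

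If $\cD$ is $\cZ$ or $\Oinf$, then $\CC\to\cD$ is a $\KK$-equivalence, so that $\st(\cD\prot\cpt)\cong\st(\cpt)$. Tensoring with isomorphic objects gives the same essential image.
\end{proof}

\begin{cor}
The unit of $\h\pNSp[\cZ^{-1}]$ has graded endomorphism ring $\ZZ[u,u^{-1}]$. The bootstrap category in $\h\pNSp[\cZ^{-1}]$ is exactly equivalent to $D(\ZZ[u,u^{-1}])$. The category $\h\pNSp[\cD^{-1}]$ is not algebraic if $\cD$ is $\cZ$, $\Oinf$, or a UHF algebra of infinite type with odd supernatural number.
\end{cor}

\begin{proof}
Combine Theorem \ref{ZK} with Corollary \ref{BootAlg} and Theorem \ref{NonAlg}. In the UHF case note that $\h\pNSp[\cD^{-1}]^\op$ contains $\st(B\prot\cD\prot\cpt)$, the image of $B\prot\cD\in\KKcat$ in $\h\ikk$, for every separable $B$.
\end{proof}

\begin{rem}\label{Open}
We do not decide whether $\KKcat$ becomes algebraic after inverting $2$, or after localizing at an odd prime, since our obstruction then vanishes. Nor do we decide whether the $\mathrm E$-theory category is algebraic, since Proposition \ref{Ideal} (4) uses a cp section.
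\end{rem}

\end{document}
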